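\documentclass{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\partial D}
\newcommand{\Dp}{\mathcal D_p}
\newcommand{\bb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nondivergence harmonic measure and rectifiability]{Nondivergence Harmonic Measure and Rectifiability of the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=\sum a^{ij}\partial_{ij}$ be uniformly elliptic in a bounded uniform domain $D\subset\R^n$ whose boundary is Ahlfors regular of dimension $d\ge n-1$ and uniformly regular for $L$. Suppose that on most Whitney balls either the divergence or the mean oscillation of the coefficient matrix is small. We prove that if the $L^p$ Dirichlet problem is solvable for some finite $p$, then $d=n-1$ and $D$ is a chord-arc domain. The same holds in divergence form, where it replaces the known Carleson condition on the gradient of the matrix by a condition on its divergence alone. In particular the conclusion holds for every bounded measurable divergence-free matrix. A nondivergence operator on the complement of the four-corner Cantor set shows that the hypothesis on the coefficients cannot be omitted.
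\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^n$, $n\ge2$, be a bounded domain, and let $A=(a^{ij})$ be a real measurable matrix on $\R^n$ with
\begin{equation}\label{ellip}
\lambda|\xi|^2\le A(x)\xi\cdot\xi,\qquad |A(x)|\le\Lambda .
\end{equation}
We treat together the operators
\[
\text{(N)}\quad Lu=\sum_{i,j}a^{ij}\partial_{ij}u\quad(A=A^t),
\qquad\qquad
\text{(D)}\quad Lu=\sum_{i,j}\partial_i(a^{ij}\partial_ju).
\]
For $g\in C(\dd)$ let $u_g\in C(\overline D)$ be the solution of $Lu=0$ in $D$, $u=g$ on $\dd$. The harmonic measure is defined by $u_g(x)=\int g\,d\omega^x$. Write $\delta(x)=\dist(x,\dd)$, and suppose that $\dd$ is $d$-regular, with surface measure $\sigma=\mathcal H^d|_{\dd}$. We say that $\Dp$ holds if
\begin{equation}\label{Dp}
\|Nu_g\|_{L^p(\sigma)}\le C_p\|g\|_{L^p(\sigma)},\qquad
Nu(Q)=\sup\{|u(x)|:|x-Q|<2\delta(x)\},
\end{equation}
for all continuous $g$. The geometric terms used in this introduction are defined in Section~\ref{prelim}.

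Rios \cite{R1} proved that in a Lipschitz domain, for operators (N) with coefficients of small BMO modulus, the validity of $\Dp$ for some $p$ is preserved by the Carleson perturbations of Fefferman, Kenig and Pipher \cite{FKP}. Further sufficient conditions appear in \cite{KP,R2,DW}. Here we ask the opposite question: what does $\Dp$ force on the domain?

For the Laplacian this is understood \cite{HMU,HLMN,AHMMT}; see the survey \cite{T}. In particular, a uniform domain with $(n-1)$-regular boundary in which $\Dp$ holds is chord-arc \cite{HMU,AHMNT}. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ} extended this statement to operators (D) for which $\delta|\nabla A|$ is bounded and $\delta|\nabla A|^2dx$ is a Carleson measure, after earlier work in \cite{HMT,TZ,AM}. David and Mayboroda \cite{DM} showed that it fails for general operators (D). To our knowledge no result of this kind is available for (N), and the known results for (D) require $A$ to be close to a constant matrix on most Whitney balls.

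We show that it is enough to control the vector $\dv A=(\sum_j\partial_ja^{ij})_i$. Let $B(x)=B_{\delta(x)/2}(x)$, and let $A_{B(x)}$ be the average of $A$ over this ball. For (N) we put
\begin{equation}\label{bN}
\bb(x)=\min\Big\{\delta(x)\sup_{B(x)}|\dv A|,\ \fint_{B(x)}|A-A_{B(x)}|\,dy\Big\},
\end{equation}
where the first entry is $+\infty$ unless $A$ is smooth in $B(x)$. For (D) we use a scaled $W^{-1,2}$ norm of $\dv A$:
\begin{equation}\label{bD}
\bb(x)=\sup\Big\{\Big|\fint_{B(x)}A\nabla\varphi\,dy\Big|:\ \varphi\in C_c^\infty(B(x)),\ \fint_{B(x)}|\nabla\varphi|^2dy\le1\Big\}.
\end{equation}
Set $T_r(Q)=B_r(Q)\cap D$ and $\Delta_r(Q)=B_r(Q)\cap\dd$.

\begin{thm}\label{main}
Let $D$ be a bounded uniform domain with $d$-regular boundary, $n-1\le d<n$. Let $L$ be of the form {\rm(N)} or {\rm(D)}, and in case {\rm(N)} assume that $D$ is uniformly regular for $L$. Suppose that $\Dp$ holds for some $1<p<\infty$. There is $\eps_0>0$, depending only on $n,d,\lambda,\Lambda,p,C_p$ and the constants in the assumptions on $D$, such that if
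\begin{equation}\label{carl}
\sup_{Q\in\dd,\ r>0}\ \frac1{r^d}\int_{T_r(Q)\cap\{\bb>\eps_0\}}\delta(x)^{d-n}\,dx=M_0<\infty,
\end{equation}
then $d=n-1$ and $D$ is a chord-arc domain. In particular $\dd$ is uniformly rectifiable. The exterior corkscrew constant depends only on $M_0$ and the quantities listed above.
\end{thm}

Uniform regularity is the quantitative solvability of the continuous Dirichlet problem (Definition~\ref{ureg}). It is automatic for (D), and for (N) it plays the role of the capacity density condition.

Condition \eqref{carl} holds for coefficients with small BMO modulus, which is the setting of \cite{R1}. By Chebyshev's inequality it also holds, for every $\eps_0$, if $\bb^2\delta^{d-n}dx$ is a Carleson measure of any norm. This covers Carleson perturbations of constant matrices and the oscillation condition of \cite{DW}. For bounded domains, Theorem~\ref{main} contains the implication of \cite{HMMTZ} quoted above. It also applies to coefficients with no regularity at all.

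\begin{cor}\label{rough}
Let $D$ be a bounded uniform domain with $d$-regular boundary, $n-1\le d<n$. Let $A$ be measurable and satisfy \eqref{ellip}. Suppose that $\dv A=0$ in the sense of distributions, or that $A$ depends only on $x_n$. If $\Dp$ holds for {\rm(N)} or for {\rm(D)} and some $p<\infty$, then $d=n-1$ and $D$ is chord-arc.
\end{cor}

In these two cases (N) can be rewritten in divergence form, and solutions are understood in that sense (Section~\ref{secmain}). The symmetric matrices with $\dv A=0$ are exactly those for which (N) is formally self-adjoint. They include cofactor matrices of Hessians, and $\sqrt{\det g}\,g^{-1}$ for a Riemannian metric $g$ in harmonic coordinates.

The method also gives results without Ahlfors regularity or without connectivity.

\begin{thm}\label{sing}
Let $D$ be a bounded domain that is uniformly regular for $L$, and let $n-1\le d<n$. Suppose that $\bb(x)\to0$ as $\delta(x)\to0$, and let $\omega=\omega^{x_0}$.
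\begin{enumerate}
\item[(a)] Let $E\subset\dd$ be a Borel set with $\mathcal H^d(E)<\infty$ and $\omega|_E\ll\mathcal H^d$. If $d>n-1$, then $\omega(E)=0$. If $d=n-1$ and $D$ is uniform and has finite perimeter, then $\omega|_E$ is $(n-1)$-rectifiable.
\item[(b)] Let $\dd$ be $d$-regular and let $V\subset\R^n$ be open. Suppose that $d>n-1$, or that for some $\tau$ the set $V$ contains no $\tau$-flat ball. Then $\omega|_V$ is carried by a set of Hausdorff dimension less than $d$.
\end{enumerate}
\end{thm}

For the Laplacian, the rectifiability in (a) is a special case of \cite{AHM3TV}, and (b) is a form of Azzam's dimension drop theorem \cite{Az}. Our last result shows that the nondivergence structure alone does not imply rectifiability.

\begin{thm}\label{example}
Let $E\subset[-\frac12,\frac12]^2$ be the four-corner Cantor set and let $D=B_{5/4}(0)\setminus E$, a uniform domain with $1$-regular boundary. There is an operator {\rm(N)}, uniformly elliptic and smooth in $D$, for which $D$ is uniformly regular and $\Dp$ holds for every $p>1$.
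\end{thm}

The earlier proofs for variable coefficients rest on the constant coefficient case, where one can differentiate the equation. That route is closed here, since a blow-up of a divergence-free matrix need not be continuous. We use instead that when $\dv A=0$, affine functions solve the adjoint equation. Limits of Green's functions then satisfy Harnack's inequality after subtraction of any affine function. As observed by Caffarelli \cite{C2}, this makes them viscosity supersolutions of an extremal equation, so Hopf's lemma is available. At a point where a ball touches the boundary, a variant of his lemma on linear behavior \cite[Lemma A1]{C1} produces a flat piece of boundary. The compactness framework is close to those of \cite{TZ,HMMTZ,Az}, and the self-similar gluing in Theorem~\ref{example} is modeled on \cite{DM}.

\begin{rem}
Divergence-free matrices can oscillate on every Whitney ball. In the plane, take $A=I+\operatorname{cof}\nabla^2\sum_jr_j^2\varphi((x-x_j)/r_j)$, where $B_{r_j}(x_j)$ are disjoint Whitney balls, $\varphi\in C_c^\infty(B_1)$ and $|\nabla^2\varphi|\le\frac12$. The restriction $d\ge n-1$ cannot be removed even for the Laplacian \cite{DJJ}; see also \cite{CJT}. Condition \eqref{carl} does not imply $\Dp$, even in a smooth domain \cite{MMS}. Finally, without uniformity we obtain flat balls at all locations and scales (Theorem~\ref{flat}), but not uniform rectifiability. We do not know whether the latter holds in that generality when $\dv A=0$.
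\end{rem}

\section{Preliminaries}\label{prelim}

The letters $C$ and $c$ denote positive constants that depend only on the parameters of the statement being proved. We write $B_r=B_r(0)$. For an open set $\Omega\ne\R^n$ we put $\rho_\Omega=\dist(\cdot,\R^n\setminus\Omega)$.

We often use the following compactness fact. If $0\notin\Omega_k$ for all $k$, then a subsequence of $\rho_{\Omega_k}$ converges locally uniformly to $\rho_\Omega$, where $\Omega$ is the open set on which the limit is positive.

\subsection{Domains and Flat Balls}
The boundary $\dd$ is \emph{$d$-regular} if $\mathcal H^d(\Delta_r(Q))\approx r^d$ for $Q\in\dd$ and $0<r<\diam D$. The domain has \emph{interior} (\emph{exterior}) \emph{corkscrews} if each such ball $B_r(Q)$ contains a ball of radius $cr$ that lies in $D$ (in $\R^n\setminus\overline D$).

The domain is \emph{uniform}, with constant $C_u\ge1$, if any $x,x'\in D$ are joined by a curve in $D$ of length at most $C_u|x-x'|$ along which
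\[
C_u\,\delta(z)\ge\min\{|z-x|,|z-x'|\}.
\]
Uniform domains have interior corkscrews. A \emph{chord-arc domain} is a uniform domain with exterior corkscrews and $(n-1)$-regular boundary. Its boundary is uniformly rectifiable \cite{DJ}.

\begin{defn}
Let $0<\tau<\frac14$. A ball $B_s(y)$ is \emph{$\tau$-flat} for $\Omega$ if there is a unit vector $e$ such that, for $x\in\overline{B_s(y)}$,
\[
\rho_\Omega(x)>0\ \text{ if }(x-y)\cdot e\ge\tau s,
\qquad
\rho_\Omega(x)<\tau s\ \text{ if }(x-y)\cdot e=0 .
\]
\end{defn}

Nothing is required on the other side of the hyperplane. These are strict inequalities on compact sets, so they persist under small uniform perturbations of $\rho_\Omega$.

\begin{lem}\label{ext}
Let $D$ be uniform and let $\tau=1/(20C_u^2)$. A ball $B_s(y)$ that is $\tau$-flat for $D$ contains a ball of radius $s/(20C_u)$ disjoint from $\overline D$.
\end{lem}

\begin{proof}
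Put $a=s/(10C_u)$ and $x=y+ae$, so that $x\in D$. Suppose that $x'\in D\cap B_{a/2}(y-ae)$. The curve joining $x$ to $x'$ has length at most $s/4$, so it crosses the hyperplane at a point $z\in B_s(y)$. Both endpoints are at distance at least $a/2$ from $z$. Hence $\delta(z)\ge a/(2C_u)=\tau s$, a contradiction.
\end{proof}

\subsection{Green's Function and Harmonic Measure}
In case (D) solutions are weak solutions. In case (N) they belong to $W^{2,n}_{\rm loc}$, and we assume throughout that on each smooth $D'\Subset D$ the problem $Lw=f$, $w|_{\partial D'}=0$, has a solution in $W^{2,n}(D')$ for every $f\in L^n(D')$. This holds if $A$ is continuous in $D$, or has locally small BMO modulus \cite{CFL,R1}. It only serves to make harmonic measure well defined, and no constant depends on it.

\begin{defn}\label{ureg}
$D$ is \emph{uniformly regular} for $L$, with constant $K\ge2$, if $u_g$ exists for every $g\in C(\dd)$ and
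\begin{equation}\label{decay}
\sup_{T_r(Q)}w\le\frac12\sup_{T_{Kr}(Q)}w^+\qquad(Q\in\dd,\ r>0)
\end{equation}
whenever $Lw\ge0$ in $T_{Kr}(Q)$, $w$ is continuous up to $\Delta_{Kr}(Q)$, and $w\le0$ there.
\end{defn}

In case (D) this follows from the capacity density condition, and hence from $d$-regularity with $d>n-2$ \cite[Chapter 6]{HKM}.

Let $D$ be uniformly regular. Exhausting $D$ by smooth domains gives the Green's function $G(x,y)\ge0$. For $f\in C_c^\infty(D)$, the function $w=\int G(\cdot,y)f(y)\,dy$ is continuous on $\overline D$, vanishes on $\dd$, and solves $Lw=-f$. Fix a pole $x_0$ and write $G=G(x_0,\cdot)$ and $\omega=\omega^{x_0}$. For $\varphi\in C_c^\infty(\R^n\setminus\{x_0\})$,
\begin{equation}\label{riesz}
\int\varphi\,d\omega=\int_DG\,L\varphi\,dy\quad\text{in case (N)},\qquad
\int\varphi\,d\omega=-\int_DA\nabla\varphi\cdot\nabla G\,dy\quad\text{in case (D)}.
\end{equation}
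In particular $L^*G=0$ in $D\setminus\{x_0\}$.

In case (N) we need the estimate of Fabes and Stroock \cite{FS}: for balls $B'\Subset B\Subset D\setminus\{x_0\}$,
\begin{equation}\label{FS}
\|G\|_{L^{n/(n-1)}(B')}\le C(n,\lambda,\Lambda,B',B)\,\|G\|_{L^1(B)} .
\end{equation}
It is proved there for smooth coefficients. It passes to our setting because on a smooth $D'\Subset D$ the Green's functions of the mollified operators converge weakly to that of $L$, by $W^{2,n}$ solvability and Aleksandrov's maximum principle.

For $x\in D$ let $\hat x\in\dd$ be a nearest boundary point. The following estimates are classical in Lipschitz domains \cite{Ba}. We include the proof because no connectivity is assumed here.

\begin{lem}\label{green}
Let $D$ be uniformly regular, $Q\in\dd$ and $x\in D$. Then $\omega^x(B_{3K\delta(x)}(\hat x))\ge\frac12$, and
\begin{align}
\omega(B_r(Q))&\le Cr^{-2}\int_{T_{2r}(Q)}G\,dy&&\text{if }x_0\notin B_{2r}(Q),\label{G1}\\
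\int_{B(x)}G\,dy&\le C\delta(x)^2\,\omega(B_{3K\delta(x)}(\hat x)),\label{G2}\\
\int_{T_{2r}(Q)\cap\{\delta<\eta r\}}G\,dy&\le C(\eta r)^2\,\omega(B_{3r}(Q))&&\text{if }0<\eta\le1/(4K).\label{G3}
\end{align}
\end{lem}

\begin{proof}
For \eqref{G1}, use \eqref{riesz} with a cutoff function equal to $1$ on $B_r(Q)$ and supported in $B_{3r/2}(Q)$. In case (D), apply also Caccioppoli's inequality and local boundedness to $G$, which is a subsolution of $L^*$ when extended by zero.

Write $\delta=\delta(x)$. Take a continuous $g$ with $0\le g\le1$ that equals $1$ on $B_{2K\delta}(\hat x)$ and is supported in $B_{3K\delta}(\hat x)$. Applying \eqref{decay} to $1-u_g$ gives $u_g\ge\frac12$ on $T_{2\delta}(\hat x)$. This proves the first assertion.

Now take $f\in C_c^\infty(B_{3\delta/4}(x))$ with $0\le f\le1$ and $f=1$ on $B(x)$, and let $w$ be its Green potential. The maximum $m$ of $w$ is attained on $\operatorname{supp}f\subset T_{2\delta}(\hat x)$. There is a function $\psi$ on $B_{2K\delta}(\hat x)$ with $L\psi\ge1$ and $-C\delta^2\le\psi\le0$. In case (N) it is a quadratic polynomial, and in case (D) it solves $L\psi=1$ with zero boundary values. Applying \eqref{decay} to $w+\psi$ gives $m\le\frac12m+C\delta^2$. Hence $w\le C\delta^2u_g$ on $\operatorname{supp}f$, and so in $D$ by the maximum principle. Evaluating at $x_0$ gives \eqref{G2}.

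For \eqref{G3}, fix $j\ge0$ and choose a maximal $2^{-j-2}\eta r$-separated subset $\{x_i\}$ of
\[
T_{2r}(Q)\cap\{2^{-j-1}\eta r\le\delta<2^{-j}\eta r\}.
\]
The balls $B(x_i)$ cover this set. The balls $B_{3K\delta(x_i)}(\hat x_i)$ lie in $B_{3r}(Q)$ and have bounded overlap. Sum \eqref{G2} over $i$ and then over $j$.
\end{proof}

\subsection{Harnack's Inequality Modulo Affine Functions}
\begin{defn}
A function $u\in C(\Omega)$ belongs to $\mathcal S_H(\Omega)$, $H\ge1$, if
\begin{equation}\label{AH}
\sup_{B_{r/2}(x)}v\le H\inf_{B_{r/2}(x)}v
\end{equation}
whenever $r<\rho_\Omega(x)/4$, $\ell$ is affine, and $v=\pm(u-\ell)$ is nonnegative in $B_r(x)$.
\end{defn}

This class is invariant under translations and dilations. Taking $\ell$ constant gives the usual decay of oscillation, so locally bounded families in $\mathcal S_H$ are locally equicontinuous. If $u_k\in\mathcal S_H(\Omega_k)$, $\rho_{\Omega_k}\to\rho_\Omega$, and $u_k\to u$ locally uniformly in $\Omega$, then $u\in\mathcal S_H(\Omega)$. To see this, add a small constant to $v$ before applying \eqref{AH}.

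\section{The main local estimate}

The next theorem makes no geometric assumption on $D$. We fix $R=40K$.

\begin{thm}\label{local}
Let $d\ge n-1$, $M\ge1$ and $0<\tau<\frac14$. There is $\eps\in(0,1)$, depending only on $n,d,\lambda,\Lambda,K,M,\tau$, with the following property. Let $D$ be uniformly regular for $L$, let $Q\in\dd$ and $r,\theta>0$, and let $\omega=\omega^{x_0}$ with $x_0\notin B_{Rr}(Q)$. Suppose that
\begin{enumerate}
\item[(i)] $\omega(B_r(Q))\ge\theta r^d$;
\item[(ii)] $\omega(B_s(P))\le M\theta s^d$ for $P\in\Delta_{Rr}(Q)$ and $\eps r\le s\le Rr$;
\item[(iii)] for each $x\in T_{Rr}(Q)$ with $\delta(x)\ge2\eps r$ there is $x'\in B_{\eps r}(x)$ with $\bb(x')\le\eps$.
\end{enumerate}
Then $d=n-1$, and $B_{Rr}(Q)$ contains a ball of radius at least $\eps r$ that is $\tau$-flat for $D$.
\end{thm}

The proof uses two lemmas.

\begin{lem}\label{limit}
There is $H=H(n,\lambda,\Lambda)$ with the following property. Let $L_k$ be operators in uniformly regular domains $D_k$, and let $x_k\in D_k$ satisfy $\bb_k(x_k)\to0$ and $\sup_k\delta_k(x_k)<\infty$. Let $B$ be a ball contained in every $B(x_k)$, and let $u_k$ be a positive multiple of a Green's function of $L_k$ with pole outside $B$. Suppose that $u_k\,dy$ converges weakly in $B$ to a Radon measure. Then the limit has a continuous density $u$, and \eqref{AH} holds for every ball $B_r(x)\Subset B$ on which $v=\pm(u-\ell)\ge0$.
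\end{lem}

\begin{lem}\label{touch}
Let $u\in\mathcal S_H(\Omega)$ be nonnegative. Let $B_s(q)\subset\Omega$ with $u(q)>0$, and let $y\in\partial B_s(q)\setminus\Omega$. Suppose that $u\le C_0\rho_\Omega^\gamma$ near $y$, with $\gamma\ge1$. Then $\gamma=1$, and for each $\tau$ there are arbitrarily small balls centered at $y$ that are $\tau$-flat for $\Omega$.
\end{lem}

We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{local}]
Suppose that the statement fails for $\eps=1/k$, for every $k\ge2$. After translating and dilating we have counterexamples $D_k,L_k$ with $Q=0$ and $r=1$. Put $\mu_k=\omega_k/\theta_k$ and $u_k=G_k/\theta_k$. Pass to a subsequence along which $\rho_{D_k}\to\rho=\rho_\Omega$ locally uniformly, and note that $0\notin\Omega$.

By \eqref{G2} and (ii), for each $x\in\Omega\cap B_{10}$,
\begin{equation}\label{mass}
\limsup_k\int_{B_{\rho(x)/3}(x)}u_k\,dy\le CM\rho(x)^{d+2}.
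\end{equation}
We may therefore assume that $u_k\,dy$ converges weakly in $\Omega\cap B_{10}$.

Let $x\in\Omega\cap B_5$. By (iii) there are $x_k\to x$ with $\bb_k(x_k)\to0$, and $B_{\rho(x)/3}(x)\subset B(x_k)$ for large $k$. By Lemma~\ref{limit}, the limit has a density $u\ge0$ that belongs to $\mathcal S_H(\Omega\cap B_5)$. Harnack's inequality on $B_{\rho(x)/5}(x)$ and \eqref{mass} give
\begin{equation}\label{upper}
u\le CM\rho^\gamma\quad\text{in }\Omega\cap B_5,\qquad\gamma=d+2-n\ge1 .
\end{equation}

Next we check that $u$ is not identically zero. By (i) and \eqref{G1}, the integral of $u_k$ over $D_k\cap B_2$ is at least $c>0$. By \eqref{G3} and (ii), the region $\{\delta_k<\eta\}$ contributes at most $CM\eta^2$ to it. Fix $\eta$ so that this is at most $c/2$. For large $k$, the compact set $\{x\in\overline{B_2}:\rho(x)\ge\eta/2\}$ then carries mass at least $c/2$ for $u_k\,dy$. Hence $u(q)>0$ for some $q\in\Omega\cap\overline{B_2}$.

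The ball $B_{\rho(q)}(q)$ lies in $\Omega\cap B_4$ and touches $\partial\Omega$ at a point $y$. Near $y$ the sets $\Omega$ and $\Omega\cap B_5$ have the same distance function. By \eqref{upper} and Lemma~\ref{touch}, we have $\gamma=1$, that is, $d=n-1$, and some ball $B'\subset B_5$ is $\tau$-flat for $\Omega$. For large $k$, the ball $B'$ is $\tau$-flat for $D_k$ and has radius at least $1/k$. This is a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{limit}}
The $u_k$ are bounded in $L^1_{\rm loc}(B)$, and $|B(x_k)|\approx|B|$. Since the limit measure is given, we may pass to subsequences. This leaves three cases.

\emph{Case 1: form {\rm(N)}, and the mean oscillation in \eqref{bN} tends to $0$.} Along a subsequence, $A_k$ converges in $L^1(B)$, hence in $L^n(B)$, to a constant matrix $\bar A$ satisfying \eqref{ellip}. By \eqref{FS}, $u_k$ converges weakly in $L^{n/(n-1)}_{\rm loc}(B)$ to a function $u$. Passing to the limit in $\int u_kL_k\varphi=0$, we find that $u$ is a distributional solution of $\sum\bar a^{ij}\partial_{ij}u=0$. So $u$ is smooth. Since $u-\ell$ solves the same equation, \eqref{AH} follows.

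\emph{Case 2: form {\rm(N)}, $A_k$ is smooth in $B$, and $b_k=\dv A_k\to0$ uniformly in $B$.} The adjoint equation reads
\[
\dv(A_k\nabla u_k+u_kb_k)=0 .
\]
By the De Giorgi--Nash--Moser estimates \cite[Theorems 8.20 and 8.22]{GT}, the $u_k$ are locally bounded and equicontinuous. Thus $u_k\to u$ locally uniformly. Because $\dv(A_k\nabla\ell)=b_k\cdot\nabla\ell$, we have
\[
\dv(A_k\nabla(u_k-\ell))=-\dv(u_kb_k)-b_k\cdot\nabla\ell .
\]
Both $u_kb_k$ and $b_k\cdot\nabla\ell$ tend to $0$ locally uniformly.

Suppose that $\pm(u-\ell)\ge0$ in $B_r(x)\Subset B$, and let $\eta>0$. For large $k$, the function $v_k=\pm(u_k-\ell)+\eta$ is positive in $B_r(x)$. The inhomogeneous Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives
\[
\sup_{B_{r/2}(x)}v_k\le H\inf_{B_{r/2}(x)}v_k+o(1).
\]
Let $k\to\infty$ and then $\eta\to0$.

\emph{Case 3: form {\rm(D)}.} Again $u_k\to u$ locally uniformly. Let $h_k$ solve $L_k^*h_k=0$ in $B$, with $\varphi_k=h_k-\ell\in W_0^{1,2}(B)$. Then
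\[
\lambda\|\nabla\varphi_k\|_2^2\le-\nabla\ell\cdot\int_BA_k\nabla\varphi_k\,dy
\le|\nabla\ell|\,\bb_k(x_k)\,|B(x_k)|^{1/2}\|\nabla\varphi_k\|_2 .
\]
So $h_k\to\ell$ in $L^2(B)$, and locally uniformly by the interior H\"older estimate. Apply Harnack's inequality to the solution $\pm(u_k-h_k)+\eta$ and pass to the limit as in Case 2. \qed

\subsection{Proof of Lemma~\ref{touch}}
\emph{Step 1: Hopf's lemma.} Let $w\in\mathcal S_H(\Omega')$, let $B_a(z)\subset\Omega'$, and let $\ell$ be affine with $v=w-\ell\ge0$ in $B_a(z)$. We claim that
\begin{equation}\label{hopf}
v(x)\ge c_H\,v(z)\,\frac{a-|x-z|}{a}\qquad\text{in }B_a(z).
\end{equation}

We may assume $v(z)>0$. By \eqref{AH}, $v\ge v(z)/H$ on $\overline{B_{a/10}(z)}$. Let $\beta=8H$ and $a/2<a'<a$, and put
\[
\phi(x)=\frac{v(z)}H\cdot\frac{|x-z|^{-\beta}-(a')^{-\beta}}{(a/10)^{-\beta}-(a')^{-\beta}} .
\]
Then $\phi\le v$ on the boundary of the annulus $a/10<|x-z|<a'$.

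Suppose that $v-\phi$ has a negative minimum at an interior point $x_1$. The matrix $\nabla^2\phi(x_1)$ has one eigenvalue $\mu>0$, with unit eigenvector $\xi$, and its other eigenvalues equal $-\mu/(\beta+1)$. Let $\ell_1$ be the affine function with $\ell_1(x_1)=v(x_1)$ and $\nabla\ell_1=\nabla\phi(x_1)$. Then
\[
(v-\ell_1)(x_1+h)\ge\tfrac12\nabla^2\phi(x_1)h\cdot h-o(|h|^2).
\]
For small $r$, the function $W=v-\ell_1+\mu r^2/(\beta+1)$ is therefore nonnegative in $B_r(x_1)$, and
\[
W(x_1)=\frac{\mu r^2}{\beta+1},\qquad W(x_1+\tfrac r2\xi)\ge\frac{\mu r^2}8 .
\]
Now \eqref{AH} gives $\beta+1\le8H$, which is false. Thus $v\ge\phi$ in the annulus. Letting $a'\to a$ proves \eqref{hopf}.

\emph{Step 2: blow-up.} We may assume that $y=0$ and $q=se$ with $|e|=1$. Write $t=x\cdot e$. By \eqref{hopf},
\[
u(x)\ge c_1(s-|x-se|)\quad\text{in }B_s(se)
\]
for some $c_1>0$. Hence $c_1t\le u(te)\le C_0t^\gamma$ for small $t>0$, and so $\gamma=1$.

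Put $u_j(x)=ju(x/j)$ and $\Omega_j=j\Omega$. Along a subsequence, $\rho_{\Omega_j}\to\rho_{\Omega_\infty}$, and $u_j\to U\in\mathcal S_H(\Omega_\infty)$ locally uniformly in $\Omega_\infty$. We have $U\ge0$, $\{t>0\}\subset\Omega_\infty$, and
\begin{equation}\label{twosided}
c_1t\le U(x)\le C_0|x|\qquad\text{for }t>0 .
\end{equation}

\emph{Step 3: $U$ is asymptotically linear in the half space.} Let $B_r^+=B_r\cap\{t>0\}$ and
\[
\alpha(r)=\inf_{B_r^+}\frac{U}{t}.
\]
This function is nonincreasing, and by \eqref{twosided} it takes values in $[c_1,C_0]$. Therefore $\alpha(r)-\alpha(3r)\to0$ as $r\to0$.

The function $V=U-\alpha(3r)t$ is nonnegative in $B_{3r}^+$. In what follows $x'$ denotes a vector orthogonal to $e$ with $|x'|\le r$. The ball $B_r(x'+re)$ lies in $B_{3r}^+$, so \eqref{hopf} gives
\[
V(x'+te)\ge c_HV(x'+re)\,t/r\qquad(0<t<r).
\]
Every point of $B_r^+$ has this form. Consequently
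\[
\inf_{x'}V(x'+re)\le c_H^{-1}r\,(\alpha(r)-\alpha(3r))=o(r).
\]
Fix $\eta\in(0,1)$. Chaining \eqref{AH} for $V$ inside $B_{3r}^+$, with a number of balls that depends only on $\eta$ and $n$, we obtain $\sup_{x'}V(x'+\eta re)=o(r)$. Thus, uniformly in $x'$,
\begin{equation}\label{small}
U(x'+\eta re)\le C_0\eta r+o(r)\qquad(r\to0).
\end{equation}

\emph{Step 4: flatness.} Let $\eta=\min\{\tau/10,\ c_1\tau/(20HC_0)\}$. Suppose that $\rho_{\Omega_\infty}(x')\ge\tau r$ for some $x'$. Apply \eqref{AH} to $U$ on $B_{\tau r/5}(x')$. With \eqref{twosided} and \eqref{small} it gives
\[
\frac{c_1\tau r}{10}\le U\Big(x'+\frac{\tau r}{10}e\Big)\le H\,U(x'+\eta re)\le\frac{c_1\tau r}{20}+o(r).
\]
This is impossible for small $r$. Fix such an $r$. Since $\{t>0\}\subset\Omega_\infty$, the ball $B_r$ is $\tau$-flat for $\Omega_\infty$. It is then $\tau$-flat for $\Omega_j$ for all large $j$ in the subsequence. Equivalently, $B_{r/j}$ is $\tau$-flat for $\Omega$. \qed

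\section{Proof of Theorem~\ref{main}}\label{secmain}

By Lemma~\ref{ext}, Theorem~\ref{main} follows from the next statement, in which no connectivity is assumed.

\begin{thm}\label{flat}
Let $D$ be a bounded domain with interior corkscrews and $d$-regular boundary, $n-1\le d<n$. Suppose that $D$ is uniformly regular for $L$ and that $\Dp$ holds. For each $0<\tau<\frac14$ there is $\eps_0>0$, depending only on $\tau,n,d,\lambda,\Lambda,K,p,C_p$ and the corkscrew and regularity constants, such that \eqref{carl} implies the following: $d=n-1$, and every ball $B_r(Q)$ with $Q\in\dd$ and $r<\diam D$ contains a $\tau$-flat ball of radius at least $cr$. Here $c$ depends also on $M_0$.
\end{thm}

\begin{proof}
A point $x\in D$ lies in the cone of every $P\in\Delta_{\delta(x)}(\hat x)$. So \eqref{Dp} gives $|u_g(x)|\le C\delta(x)^{-d/p}\|g\|_{L^p(\sigma)}$, and therefore
\begin{equation}\label{RH}
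\omega^x(E)\le C\big(\sigma(E)/\delta(x)^d\big)^{1/p}
\end{equation}
for Borel sets $E\subset\dd$. This is the only use we make of $\Dp$.

Fix $Q$ and $r$. Choose $x_0\in T_{r/(20K)}(Q)$ with $\delta_0=\delta(x_0)\approx r$. Put $\omega=\omega^{x_0}$ and $\Delta=\Delta_{3K\delta_0}(\hat x_0)$. Then $\Delta\subset B_{r/5}(Q)$, and $\omega(\Delta)\ge\frac12$ by Lemma~\ref{green}.

\emph{A large set on which $\omega$ is comparable to $\sigma$.} Let $F$ be the set of $P\in\Delta$ such that
\begin{equation}\label{good}
M_1^{-1}(s/r)^d\le\omega(B_s(P))\le M_1(s/r)^d\qquad(0<s\le r).
\end{equation}
By the Vitali covering lemma, the points of $\Delta$ where the upper bound fails have $\sigma$-measure at most $Cr^d/M_1$. By \eqref{RH} their $\omega$-measure is at most $CM_1^{-1/p}$.

By the Besicovitch covering theorem, the points where the lower bound fails are covered by balls $B_{s_i}(P_i)$ of bounded overlap with $\omega(B_{s_i}(P_i))<M_1^{-1}(s_i/r)^d$. Since $\sum s_i^d\le Cr^d$, these points have $\omega$-measure at most $C/M_1$.

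Fix $M_1$ so large that $\omega(F)\ge\frac14$. Then $\sigma(F)\ge cr^d$, by \eqref{RH}. Let $\eps_0=\eps$ be the number given by Theorem~\ref{local} for $M=2^dM_1^2$ and $\tau$. It does not depend on $M_0$.

\emph{Choice of a location and a scale.} For $j\ge0$ put $s_j=2^{-j}\delta_0/(4R)$. Call a pair $(P,j)$, with $P\in F$, \emph{bad} if at least one of the following holds:
\begin{enumerate}
\item[(I)] some $P'\in\Delta_{Rs_j}(P)$ satisfies $\dist(P',F)\ge\eps s_j$;
\item[(II)] some $x\in T_{Rs_j}(P)$ with $\delta(x)\ge2\eps s_j$ satisfies $\bb>\eps$ throughout $B_{\eps s_j}(x)$.
\end{enumerate}
Define
\begin{align*}
Y_j&=\{P''\in\Delta_r(Q):\ \eps s_j/2\le\dist(P'',F)\le2Rs_j\},\\
Z_j&=\{x\in T_r(Q):\ \bb(x)>\eps,\ \eps s_j\le\delta(x)\le2Rs_j\},
\end{align*}
and let $\nu_j=\sigma|_{Y_j}+\delta^{d-n}dx|_{Z_j}$. A point belongs to at most $C\log(R/\eps)$ of the sets $Y_j$, and the same is true of the $Z_j$. By \eqref{carl},
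\[
\sum_j\nu_j(\R^n)\le C_\eps(1+M_0)r^d .
\]

In case (I) we have $\Delta_{\eps s_j/2}(P')\subset Y_j$, and in case (II) we have $B_{\eps s_j}(x)\subset Z_j$. So a bad pair satisfies $\nu_j(B_{2Rs_j}(P))\ge c_\eps s_j^d$. If $(P,j)$ is bad for every $P\in F$, Fubini's theorem gives
\[
c_\eps s_j^d\,\sigma(F)\le\int_F\nu_j(B_{2Rs_j}(P))\,d\sigma(P)\le Cs_j^d\,\nu_j(\R^n).
\]
Since $\sigma(F)\ge cr^d$, this can happen for at most $J=C_\eps(1+M_0)$ values of $j$. Hence some pair $(P,j)$ with $j\le J$ is not bad.

\emph{Conclusion.} We apply Theorem~\ref{local} with center $P$, radius $s_j$ and $\theta=M_1^{-1}r^{-d}$. The pole lies outside $B_{Rs_j}(P)$. Condition (i) follows from \eqref{good}, and (iii) is the negation of (II).

For (ii), let $P'\in\Delta_{Rs_j}(P)$ and $\eps s_j\le s\le Rs_j$. As (I) fails, $B_s(P')\subset B_{2s}(P'')$ for some $P''\in F$. Thus
\[
\omega(B_s(P'))\le2^dM_1(s/r)^d=M\theta s^d .
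\]

We conclude that $d=n-1$, and that $B_{Rs_j}(P)\subset B_r(Q)$ contains a $\tau$-flat ball of radius at least $\eps s_j\ge c\,\eps2^{-J}r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rough}]
If $\dv A=0$, then $\bb\equiv0$ in \eqref{bD}. If $A$ is also symmetric, (N) and (D) coincide. So Theorem~\ref{main} applies.

Now let $A=A(x_n)$. After division by $a^{nn}$, the operator (N) takes the form (D) with the matrix
\[
\tilde a^{ij}=\frac{a^{ij}}{a^{nn}},\qquad
\tilde a^{in}=\frac{2a^{in}}{a^{nn}},\qquad
\tilde a^{ni}=0,\qquad
\tilde a^{nn}=1\qquad(i,j<n).
\]
It therefore suffices to treat (D). The functions
\[
h_i(x)=x_i-\int_0^{x_n}\frac{a^{in}}{a^{nn}}\,ds\quad(i<n),
\qquad
h_n(x)=\int_0^{x_n}\frac{ds}{a^{nn}}
\]
solve $L^*h_i=0$, and $h=(h_1,\dots,h_n)$ is a bi-Lipschitz map of $\R^n$. In the variables $y=h(x)$ we obtain an operator (D) for which the coordinate functions are adjoint solutions. Its matrix is therefore divergence-free.

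Uniformity, $d$-regularity, \eqref{RH} and exterior corkscrews are preserved by bi-Lipschitz maps. Apply the proof of Theorem~\ref{flat} and Lemma~\ref{ext} in $h(D)$.
\end{proof}

\section{Proof of Theorem~\ref{sing}}

Since $\bb\to0$ at the boundary, condition (iii) of Theorem~\ref{local} holds for any fixed $\eps$ once $r$ is small.

\subsection{Proof of (a)}
By the density theorems for Hausdorff measures \cite[Chapter 6]{Mat},
\[
0<\limsup_{r\to0}r^{-d}\omega(B_r(Q))<\infty
\]
for $\omega$-a.e.\ $Q\in E$. By the differentiation theorem for Radon measures, $\omega$-a.e.\ such $Q$ is a point of $\omega$-density of one of the sets
\[
F_m=\{P\in\dd:\ \omega(B_s(P))\le ms^d\text{ for all }s>0\},\qquad m\in\mathbb N .
\]
Fix such a $Q\in F_m$. Choose $\theta>0$ and $r_k\to0$ with $\omega(B_{r_k}(Q))\ge\theta r_k^d$. Let $\eps$ correspond to $M=2^dm/\theta$ and to $\tau$, which we take from Lemma~\ref{ext} when $D$ is uniform.

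Let $P\in\Delta_{Rr_k}(Q)$ and $\eps r_k\le s\le Rr_k$. If $B_s(P)$ meets $F_m$, then $\omega(B_s(P))\le m(2s)^d$. If it does not, then
\[
\omega(B_s(P))\le\omega(B_{2Rr_k}(Q)\setminus F_m)=o(r_k^d).
\]
So Theorem~\ref{local} applies for large $k$. For $d>n-1$ this is impossible, and hence $\omega(E)=0$.

Let $d=n-1$ and let $D$ be uniform. By Lemma~\ref{ext}, each $B_{Rr_k}(Q)$ with $k$ large contains an exterior ball of radius comparable to $r_k$. Thus both $D$ and its complement have positive upper Lebesgue density at $Q$, so $Q$ lies in the essential boundary of $D$. For a set of finite perimeter, the essential boundary is $(n-1)$-rectifiable, by the theorems of De Giorgi and Federer \cite[Theorems 3.59 and 3.61]{AFP}. \qed

\subsection{Proof of (b)}
We follow the scheme of Bourgain \cite{Bo}, as used in \cite{Az}. Let $\mathcal I_k$ be the dyadic cubes of generation $k$ on $\dd$ \cite{Da}. Each $I\in\mathcal I_k$ has diameter at most $C2^{-k}$ and contains a boundary ball $\Delta_{a2^{-k}}(Q_I)$, with $a>0$ fixed. Put $\Theta(I)=\omega(I)/\sigma(I)$.

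We claim that there is an $N$ with the following property. If $I\in\mathcal I_k$ is small, $B_{a2^{-k}}(Q_I)\subset V$ and $\omega(I)>0$, then some $I'\in\mathcal I_{k+N}$ contained in $I$ satisfies $\Theta(I')/\Theta(I)\notin[\frac12,2]$.

Suppose not, and put $r=a2^{-k}/(4R)$. Then
\[
\omega(B_s(P))\approx\Theta(I)s^d\qquad\text{for }P\in\Delta_{Rr}(Q_I),\quad C2^{-N}r\le s\le Rr,
\]
with constants independent of $N$. These constants determine $M$, and hence $\eps$, in Theorem~\ref{local}. If $C2^{-N}\le\eps$, that theorem contradicts our hypothesis. This proves the claim.

For the cubes $I'\in\mathcal I_{k+N}$ in $I$, put $p_{I'}=\omega(I')/\omega(I)$ and $q_{I'}=\sigma(I')/\sigma(I)\ge c2^{-Nd}$. The claim gives
\[
\sum\sqrt{p_{I'}q_{I'}}=1-\frac12\sum\big(\sqrt{p_{I'}}-\sqrt{q_{I'}}\big)^2\le\mu<1,
\]
with $\mu$ independent of $I$. Fix a sufficiently small cube $I\in\mathcal I_k$ near a point of $V\cap\dd$, and iterate. Summing over its descendants in $\mathcal I_{k+mN}$, we get
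\[
\sum\sqrt{\omega(I')\sigma(I')}\le C\mu^m .
\]

The descendants with $\Theta(I')\le\mu^{-m}$ have total $\omega$-measure at most $C\mu^{m/2}$. The others have total $\sigma$-measure at most $\mu^m$, so there are at most $C\mu^m2^{(k+mN)d}$ of them. By the Borel--Cantelli lemma, $\omega$-a.e.\ point of $I$ lies in a cube of the second kind for all large $m$. The set of such points has dimension at most $d-N^{-1}\log_2(1/\mu)$. Countably many cubes $I$ cover $V\cap\dd$. \qed

\section{Proof of Theorem~\ref{example}}

The set $E$ is the attractor of the four maps $S_i(x)=c_i+x/4$, where $c_i=(\pm\frac38,\pm\frac38)$. For a word $\alpha$, let $S_\alpha$ be the corresponding composition and $E_\alpha=S_\alpha E$. Let $\nu$ be the probability measure on $E$ with $\nu(E_\alpha)=4^{-|\alpha|}$; it is comparable to $\sigma|_E$.

The discs $B_{7/20}(c_i)$ are disjoint and lie in $B_{9/10}$. Put
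\[
U=B_{5/4}\setminus\bigcup_iB_{1/4}(c_i),\qquad\mathcal A=\{1\le|x|<5/4\}.
\]
The sets $S_\alpha U$ cover $D$, and they overlap only in the annuli $S_\alpha\mathcal A$.

\subsection{The Operator}
We first construct a positive definite matrix field $X$ on $U$ with $\dv\dv X=0$.

Let $m(r)$ be smooth and nondecreasing, equal to $\frac14$ for $r\le\frac13$ and to $1$ near $r=\frac7{20}$. In polar coordinates about each $c_i$ put
\[
P=m\,e_r\otimes e_r+(rm)'\,e_\theta\otimes e_\theta ,
\]
and put $P=I$ outside the four discs. This field is smooth and positive definite. It satisfies $\dv\dv P=0$, because
\[
r\operatorname{tr}(P\nabla^2\varphi)=\partial_r(rm\,\partial_r\varphi)+r^{-1}(rm)'\partial_\theta^2\varphi .
\]

Let $h$ be smooth on $U$, equal to $\log|x|$ for $|x|\ge\frac9{10}$ and to $\frac14\log(4|x-c_i|)$ for $|x-c_i|\le\frac13$. Then $\Delta h$ has compact support in the connected open set $U_0=B_1\setminus\bigcup_i\overline{B_{5/16}(c_i)}$. For affine $\ell$, Green's formula gives
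\[
\int\ell\,\Delta h\,dx=2\pi\Big(\ell(0)-\frac14\sum_i\ell(c_i)\Big)=0 .
\]
Hence $\Delta h=\dv Y$ for a vector field $Y\in C_c^\infty(U_0)$, and $\int Y=-\int x\,\Delta h=0$. Writing each component of $Y$ as a divergence and symmetrizing, we find a symmetric $W\in C_c^\infty(U_0)$ with $\dv\dv W=\Delta h$.

For a large constant $T$, the field
\[
X=TP+hI-W
\]
is positive definite and satisfies $\dv\dv X=0$. On $\mathcal A$ we have $X=(T+\log|x|)I$ and $X\circ S_i=X/4$. So $A=2X/\operatorname{tr}X$ equals $I$ on $\mathcal A$ and on each $S_i\mathcal A$. The rule $A\circ S_i=A$ extends it to a smooth, uniformly elliptic matrix on $D$. Let $L$ be the corresponding operator (N).

Let $[u]_r$ denote the mean of $u$ over $\partial B_r$. A solution of $Lu=0$ is harmonic in $\mathcal A$, where $[u]_r$ is affine in $\log r$. With $T'=T/\log\frac54$, define
\[
\Phi(u)=[u]_1-T\frac{d}{dr}[u]_r\Big|_{r=1}=(1+T')[u]_1-T'[u]_{5/4}.
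\]
Integrating $\operatorname{tr}(X\nabla^2u)=0$ by parts twice over $U\cap B_1$ gives $\Phi(u)=\frac14\sum_i\Phi(u\circ S_i)$. By iteration,
\begin{equation}\label{mart}
\Phi(u)=4^{-k}\sum_{|\alpha|=k}\Phi(u\circ S_\alpha)
\end{equation}
for solutions in $D_k=B_{5/4}\setminus\bigcup_{|\alpha|=k}S_\alpha\overline{B_1}$ with continuous boundary values that are smooth on the inner circles.

\subsection{Uniform Regularity}
Let $v_k$ be the solution in $D_k$, $k\ge1$, that equals $1$ on $\partial B_{5/4}$ and $0$ on the inner circles. Every term on the right of \eqref{mart} is nonpositive, so $[v_k]_1\le T'/(1+T')$. By Harnack's inequality and the maximum principle, $v_k\le1-\kappa$ in $D_k\cap B_1$, with $\kappa>0$ independent of $k$.

Compare with $v_k\circ S_\alpha^{-1}$ and let $k\to\infty$. For a subsolution $w$ that is continuous up to $E_\alpha$ and nonpositive there, we obtain
\begin{equation}\label{cell}
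\sup_{D\cap S_\alpha B_1}w\le(1-\kappa)\sup_{D\cap S_\alpha B_{5/4}}w^+ .
\end{equation}
Since $S_iB_{5/4}\subset B_1$, this estimate can be iterated, and it gives \eqref{decay} at the points of $E$. The same estimate holds in $D_k$ for $|\alpha|<k$. So for $g\in C(\R^2)$ the solutions in $D_k$ with data $g$ are equicontinuous, and a subsequence converges to $u_g$. Near $\partial B_{5/4}$ the operator is the Laplacian. Thus $D$ is uniformly regular.

\subsection{The $L^p$ Estimate}
Letting $k\to\infty$ in \eqref{mart} gives $\Phi(u_g)=\int_Eg\,d\nu$.

First let $g\ge0$ vanish on $\partial B_{5/4}$. Then $(1+T')[u_g]_1=\int g\,d\nu$, and so $u_g\approx\int g\,d\nu$ on $\partial B_1$ by Harnack's inequality.

Suppose in addition that $g$ is supported in $E_\alpha$, and let $u_\alpha\le1$ be the solution with data $\chi_{E_\alpha}$. By Harnack's inequality there is a number $\mu$ such that $u_g\approx\mu u_\alpha$ on $S_\alpha\partial B_1$. By the maximum principle the same holds outside this circle. Evaluating on $\partial B_1$ shows that $\mu\approx\fint_{E_\alpha}g\,d\nu$. Using Harnack's inequality once more,
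\begin{equation}\label{avg}
u_g\le C\fint_{E_\alpha}g\,d\nu\qquad\text{on }S_\alpha U .
\end{equation}

Now drop the assumption that $g$ is supported in $E_\alpha$. Let $x\in S_\alpha U$ with $|\alpha|=k$, and let $\alpha_j$ be the initial segment of $\alpha$ of length $j$. Split $g$ into its restrictions to $E_\alpha$ and to the sets $E_{\alpha_j}\setminus E_{\alpha_{j+1}}$, $j<k$. By \eqref{avg} and \eqref{cell},
\[
u_g(x)\le C\sum_{j=0}^k(1-\kappa)^{k-j}\fint_{E_{\alpha_j}}g\,d\nu .
\]
Hence $Nu_g\le C\mathcal Mg$, where $\mathcal M$ is the Hardy--Littlewood maximal operator on $(\dd,\sigma)$.

If instead $g\ge0$ is supported on $\partial B_{5/4}$, then $\Phi(u_g)=0$, and so $[u_g]_1\le[u_g]_{5/4}$. Thus $u_g\le C\int g\,d\sigma$ in $D\cap\overline{B_1}$. In $\mathcal A$, the function $u_g$ is bounded by this constant plus the Poisson integral of $g$. Again $Nu_g\le C\mathcal Mg$.

By linearity and the maximal theorem, $\Dp$ holds for every $p>1$. \qed

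\end{document}
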